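\documentclass[10pt]{amsart}
\usepackage{amssymb,geometry}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\frg}{\mathfrak g}
\newcommand{\frh}{\mathfrak h}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\st}{\mathrm{st}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Fourier--Jacobi branching for $\Sp(2n,\C)$]{The Fourier--Jacobi Branching Law for $\Sp(2n,\C)$ and a Lefschetz Principle for Classical Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

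\begin{abstract}
Let $\pi$ and $\sigma$ be arbitrary irreducible Casselman--Wallach representations of $\Sp_{2n}(\C)$, and let $\omega$ be the Weil representation. We give a necessary and sufficient condition on the Langlands parameters for $\pi\otimes\sigma\otimes\omega$ to have an invariant functional: two explicit polynomials must satisfy a Lefschetz theorem on Schubert varieties. We deduce that these Fourier--Jacobi multiplicities are computed by branching from $\SO_{2n+1}(\C)$ to $\SO_{2n}(\C)$. We also give an interlacing rule. It is always sufficient, and it is necessary under a sign condition which cannot be dropped.
\end{abstract}

\maketitle

\section{Introduction}

Different groups often have representation theories which are governed by the same geometry. Harish-Chandra's Lefschetz principle is the classical expression of this idea. Chan and Wong \cite{CW} realized it for $\mathrm{GL}_n(\C)$ and $\mathrm{GL}_m(\mathbb Q_p)$ by tensoring with a standard representation. They single out branching laws as a further target. The obstacle they note is that restriction destroys admissibility.

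For $p$-adic general linear groups, Chan \cite{Ch22} found the quotient branching law for all irreducible representations, and Pattanayak \cite{Pa25} made it algorithmic. For the other pairs of Gan--Gross--Prasad \cite{GGP12,GGP20}, the laws in arbitrary rank that we know from the literature concern generic or Arthur type parameters. See \cite{Fr,Che,CC25} for Archimedean fields and \cite{CCW26} for $p$-adic fields. Kobayashi--Speh \cite{KS25} and Kobayashi \cite{Ko26} showed that multiplicities are stable under translation away from certain hyperplanes, which they call fences.

This paper treats all irreducible representations in the basic Fourier--Jacobi case over $\C$. Put
\[ m(\pi,\sigma)=\dim\Hom_{\Sp_{2n}(\C)}(\pi\widehat\otimes\sigma\widehat\otimes\omega,\C). \]
This number is $0$ or $1$ by \cite{SZ12}. Computing it amounts to listing the irreducible quotients of $\pi\widehat\otimes\omega$.

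Some notation is required to state the answer. An irreducible representation of a complex classical group of rank $n$ is a Langlands quotient $J(\lambda,\mu)$, where $\lambda,\mu\in\C^n$ and $\lambda-\mu\in\Z^n$. We use the convention of \cite{CW}, so the trivial representation is $J(\rho,\rho)$. The {\bf diagram} of $J(\lambda,\mu)$ is the collection of $2n$ labelled points $\pm(\lambda_i,\mu_i)\in\C^2$. Points with different labels count as distinct. The {\bf class} of a point is its first coordinate modulo $\Z$. We give the classes $0$ and $\frac12$ a {\bf type}:
\[
\begin{array}{c|ccc}
 & \Sp_{2n} & \SO_{2n+1} & \SO_{2n}\\ \hline
\text{class }0 & \text{symplectic} & \text{symplectic} & \text{orthogonal}\\
\text{class }\frac12 & \text{orthogonal} & \text{symplectic} & \text{orthogonal}
\end{array}
\]

A diagram $P$ determines a point $x$ of a partial flag variety. A second diagram $Q$ determines a family of polynomials $f_v$ on an affine neighbourhood of $x$, written down in \eqref{eq f}. We say that $Q$ {\bf supports} $P$ if, for generic $v$, the intersection cohomology of each larger Schubert variety in this neighbourhood injects into that of the complement of $\{f_v=0\}$ (Definition \ref{def support}).

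\begin{theorem}[=Theorem \ref{thm law}]\label{intro law}
Let $\pi,\sigma$ be irreducible representations of $\Sp_{2n}(\C)$ with diagrams $P,Q$. Then $m(\pi,\sigma)=1$ if and only if $P$ and $Q$ support each other.
\end{theorem}

Write $m_{\Sp}(P,Q)$ for this multiplicity. Write $m_{\SO}(P,Q)$ for $\dim\Hom_{\SO_{2n}(\C)}(\pi'\widehat\otimes\sigma',\C)$, where $\pi'$ and $\sigma'$ are irreducible representations of $\SO_{2n+1}(\C)$ and $\SO_{2n}(\C)$ with diagrams $P$ and $Q$. The following is our Lefschetz principle.

\begin{theorem}[=Theorem \ref{thm transfer}]\label{intro transfer}
If $P$ has no point of class $\frac12$ and $Q$ has no point of class $0$, then $m_{\Sp}(P,Q)=m_{\SO}(P,Q)$. In general, $m_{\Sp}(P,Q)$ is an explicit product of two multiplicities $m_{\SO}$.
\end{theorem}

We next make the law concrete. For points of the same diagram, write $p'<p$ if $p-p'\in(\Z_{>0})^2$. For points of different diagrams, write $q<p$ if $p-q\in(\frac12+\Z_{\geq0})^2$.

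\begin{definition}\label{def interlace}
A {\bf matching} of size $m\geq1$ in $P$ consists of distinct points $p^1,\ldots,p^m$ and distinct points $r^1,\ldots,r^m$ of $P$, all in one class, with $r^i<p^i$. The two lists may overlap. If the class is orthogonal, the partial map $p^i\mapsto-r^i$ is required to have no cycle of odd length.

The matching is {\bf deficient} if fewer than $m$ points $q\in Q$ satisfy $r^i<q<p^j$ for some $i,j$. Deficient matchings in $Q$ are defined symmetrically. We say that $P$ and $Q$ {\bf interlace} if neither has a deficient matching.
\end{definition}

\begin{theorem}\label{intro explicit}
Let $\pi,\sigma,P,Q$ be as in Theorem \ref{intro law}.
\begin{itemize}
\item (Theorem \ref{thm isolated}) $Q$ supports $P$ whenever an explicit system of polynomial equations has an isolated solution at the origin.
\item (Theorem \ref{thm sufficient}) If $P$ and $Q$ interlace, then $m(\pi,\sigma)=1$.
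\item (Theorem \ref{thm necessary}) The converse holds if all points $(a,b)$ of class $0$ in $P$ and $Q$ satisfy $ab\geq0$. In particular it holds for all pairs of spherical representations.
\item (Example \ref{ex shield}) The converse is false in general, already for $\Sp_6(\C)$.
\end{itemize}
\end{theorem}

Theorems \ref{intro law} and \ref{intro transfer} cover all irreducible representations. We do not obtain a purely combinatorial criterion for every pair which violates the sign condition.

The proof applies translation functors to one universal module, and so never leaves the category of Harish-Chandra modules. We compute the coinvariants of projective objects as local cohomology, by comparing two reflexive modules at primes of height one. This method of comparison is standard in Soergel's theory \cite{So90,Fi06}.

Several ideas come from earlier work. The differential of $f_v$ at $x$ is the moment map by which Gan--Gross--Prasad, following Yun, describe relevant Arthur parameters \cite[Section 4]{GGP20}. Our local cohomology is an Archimedean counterpart of the $L$-sheaves of \cite{BZSV}. Generic conormal vectors and matchings were used for parabolic induction by Lapid--M\'inguez \cite{LM18}. Proposition \ref{prop head}(1) is the analogue of the multiplicity one theorems for $p$-adic standard modules in \cite{MW12,Ch23}.

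\section{Preliminaries}

\subsection{The two pairs}

We treat two cases at once. In both, $G=G_1\times G_2$ and $H\cong G_2$ is embedded diagonally.
\begin{itemize}
\item (FJ) $G_1=G_2=\Sp_{2n}(\C)$, $\omega$ is the Weil representation, and $\mathcal A$ is the Weyl algebra of $\C^{2n}$.
\item (B) $G_1=\SO_{2n+1}(\C)$, $G_2=\SO_{2n}(\C)$, and $\omega=\mathcal A=\C$.
\end{itemize}
Let $U=U(\frg)$, with centre $Z=Z_1\otimes Z_2$. The Lie algebra $\frh$ embeds diagonally in $\widetilde U=U\otimes\mathcal A$. Put $M=\widetilde U/\widetilde U\frh$. It is free as a left module over $U(\frg_1)$, and also over $U(\frg_2)$.

Using a compact conjugation which preserves $H$, we identify Harish-Chandra modules of $G$ with Harish-Chandra $U$-bimodules \cite{BG80}. The Harish-Chandra module of $\omega$ becomes the bimodule $\mathcal A$. The algebraic invariant functionals on $X\otimes\mathcal A$ then form the dual space of
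\[ C(X)=(X\otimes_UM)^H. \]
The functor $C$ is right exact. We abbreviate $X\otimes_UN$ to $XN$, and similarly for bimodules over one factor.

\begin{lemma}\label{lem exist}
For any principal series $I_1,I_2$ of $G_1,G_2$, there is a non-zero continuous $H$-invariant functional on $I_1\widehat\otimes I_2\widehat\otimes\omega$.
\end{lemma}

\begin{proof}
Case (B) is \cite[Theorem B]{Fr}. For (FJ) we use the argument of \cite{GSS}. Let $G^J$ be the Jacobi group, with Borel subgroup $B^J$. The representation $I_2\widehat\otimes\omega$ of $G^J$ is Schwartz induced from a character of $B^J$ which is unitary on the unipotent radical. So we need a non-zero tempered distribution on $G^J$ which transforms under $B^J\times B$ by a prescribed character.

The stabilizer of a generic pair of flags is a maximal torus, and this torus has a free open orbit on $\C^n$. Hence $B^J\times B$ has a free open orbit on $G^J$. The orbit is affine, so its complement is the zero set of a semi-invariant $F$. Let $u$ be the function on the orbit with the prescribed character. Then $u|F|^{2s}$ is a tempered distribution for $\mathrm{Re}(s)\gg0$. It continues meromorphically in $s$ by Bernstein's theorem. Its leading coefficient at $s=0$ is the required distribution.
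\end{proof}

\subsection{The geometry of two diagrams}\label{ss geometry}

Let $P$ and $Q$ be the diagrams of $J(\lambda,\mu)$ and $J(\xi,\eta)$. These are representations of the two factors of $G$, in either order. Write $Q=\{\pm q^1,\ldots,\pm q^n\}$ with $q^j=(\xi_j,\eta_j)$. Coordinates of points are denoted by subscripts and are compared by their real parts. We write $p+p'>0$ for $-p'<p$.

Let $V$ have a basis $\{e_p\}_{p\in P}$, and let $V=\bigoplus V_c$ be its decomposition by classes. Give $V$ a non-degenerate form which pairs $e_p$ with $e_{-p}$. We take it alternating on a symplectic class, symmetric on an orthogonal class, and of either kind on each remaining $V_c\oplus V_{-c}$. Let $\widehat G$ be the identity component of the group of isometries which preserve every $V_c$. Let $T$ be its diagonal torus, and let $t_p$ be the weight of $e_p$.

For $i=1,2$, the sub-spaces $\mathrm{span}\{e_p:p_i>a\}$ form a filtration $V^i$ of each $V_c$. Let $\cX$ be the $\widehat G$-orbit of $x=V^1$, and let $\widehat P$ be the stabilizer of $V^2$. We denote the $\widehat P$-orbits in $\cX$ by $O_y$, order them by closure, and write $\IC_y$ for their intersection complexes. These complexes satisfy parity vanishing.

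For $q\in Q$, let $V_{(q)}$ be the space of class $q_1+\frac12$. It is the sum of four quadrants
\[ V_{(q)}=V_{>q}\oplus V_{<q}\oplus V_{NW}\oplus V_{SE}. \]
Here $NW$ means $p_1<q_1$ and $p_2>q_2$, and $SE$ means the opposite. Let $D_q$ be $1$ on $V_{NW}$, $-1$ on $V_{SE}$, and $0$ on the other two quadrants. Let $V^i_q\subset V_{(q)}$ be spanned by the $e_p$ with $p_i>q_i$. Put
\[ \mathcal E=\bigoplus_jV_{(q^j)},\qquad \cK=\Big\{(gx,w)\in\cX\times\mathcal E:\ w_j\in gV^1_{q^j}\cap V^2_{q^j}\text{ for all }j\Big\}. \]
The set $\cK$ is closed and $\widehat P$-stable. It is a vector bundle over each orbit.

Let $\mathfrak n\subset\mathrm{Lie}\,\widehat G$ consist of the operators which strictly lower the first coordinate. The map $A\mapsto(1+A)(1-A)^{-1}x$ identifies $\mathfrak n$ with an open set $\cU\subset\cX$, which a cocharacter of $T$ contracts to $x$. The subspace $\mathcal N\subset\mathfrak n$ of operators which lower both coordinates is transversal to $O_x$ at $x$.

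Let $g=(1+A)(1-A)^{-1}$. The vector $(1+A)z$ lies in $gV_q^1\cap V_q^2$ exactly when $(1-A)z\in V^1_q$ and $(1+A)z\in V_q^2$. Comparing the four components, we see that this is equivalent to
\begin{equation}\label{eq chart}
z=(1-D_qA)^{-1}a\ \text{ for some }a\in V_{>q},\qquad\text{and}\qquad Az\text{ has no component in }V_{<q}.
\end{equation}
This holds for $A\in\mathfrak n$, and also for all $A$ in a Zariski neighbourhood of $0$ in $\mathrm{Lie}\,\widehat G$. The first condition alone defines a subbundle $\cU\times\cK_x$ of $\cU\times\mathcal E$, which contains $\cK|_{\cU}$.

Let $\mathcal V=\bigoplus_{q\in Q}V_{>q}$. For $A\in\mathfrak n$ and $v=(a_q)\in\mathcal V$, put
\begin{equation}\label{eq f}
f_v(A)=f(A,v)=\sum_{j=1}^n\big\langle A(1-D_{q^j}A)^{-1}a_{q^j},\ a_{-q^j}\big\rangle .
\end{equation}
This is a polynomial, because $D_qA$ is nilpotent. The space $V_{>-q}$ is dual to $V_{<q}$. Hence $\cK|_\cU$ is the subset of $\cU\times\cK_x$ on which $f$ vanishes for all values of the $a_{-q^j}$.

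\begin{definition}\label{def support}
We say that $Q$ {\bf supports} $P$ if, for generic $v\in\mathcal V$ and all $y>x$, the restriction map
\[ H^*(\cU,\IC_y)\longrightarrow H^*(\cU\setminus\{f_v=0\},\IC_y) \]
is injective. By the contraction, the source is the stalk of $\IC_y$ at $x$.
\end{definition}

\subsection{Projective bimodules}\label{ss soergel}

Let $\mathfrak a$ be the factor of $\frg$ belonging to $P$, and let $\mathfrak b$ be the other factor. We choose the parameter so that $\mathrm{Re}(\mu)$ is dominant and $\lambda$ is antidominant for the stabilizer of $\mu$. We do the same for $(\xi,\eta)$. Put $R_{\mathfrak a}=\C[[t_1,\ldots,t_n]]$, the completion of $H_T^*(\mathrm{pt})$.

A {\bf projective bimodule} is a direct summand of $(U(\mathfrak a)\otimes_{Z(\mathfrak a)}R_{\mathfrak a})\otimes E$. Here $Z(\mathfrak a)\to R_{\mathfrak a}$ is the character $\mu+t$, and $E$ is a finite-dimensional module of the group. We use the following facts about the block of $J(\lambda,\mu)$.
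\begin{enumerate}
\item[(a)] \cite{BG80}, \cite[Chapters 6, 7]{Ja83}. The simple bimodules $L_y$ and their projective covers $\Theta_y$ are indexed by the orbits $O_y$, with $L_x=J(\lambda,\mu)$. There is a principal series $\Delta_x$ with head $L_x$ whose other composition factors are $L_y$ with $y>x$. It is the bimodule of locally finite maps from the Verma module of highest weight $\mu-\rho$ to that of highest weight $\lambda-\rho$.
\item[(b)] \cite{So90,Fi06}. Let $\Xi$ be the projective cover attached to the open orbit. Its head is the only simple object with minimal annihilator. Put $\mathbb V=\Hom(\Xi,-)$ and $S=\mathrm{End}(\Xi)$. Then $S$ is the completion of $H_T^*(\cX)$, and $\mathbb V\Theta_y$ is the completion of $H^*_T(\cX,\IC_y)$. The functor $\mathbb V$ identifies $\Hom(\Theta_y,\Theta_{y'})$ with the completion of $\mathrm{Ext}_T^*(\IC_y,\IC_{y'})$. The corresponding functor on the deformed category $\mathcal O$ is fully faithful on modules with a Verma flag \cite[Theorem 10]{Fi06}.
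\end{enumerate}
The $T$-fixed points of $\cX$ correspond to the weights $\lambda'$ in the orbit of $\lambda$ under the integral Weyl group. Over the fraction field, the left centre acts by $\lambda'+t$ on the summand of $\mathbb V\Theta$ supported at $\lambda'$.

\begin{remark}\label{rmk BC}
For $\mathfrak a=\mathfrak{sp}_{2n}$, the dual group has a factor $\SO_{2k+1}$ where our $\widehat G$ has $\Sp_{2k}$. This does not affect (b). The modules $\mathbb V\Theta_y$ are the summands of Bott--Samelson modules, so they depend only on the integral Weyl group as a reflection group. This coincidence is the reason for Theorem \ref{intro transfer}.
\end{remark}

\section{Translations of the universal module}

\subsection{Tensoring with the standard representation}

\begin{lemma}\label{lem free}
We have $\mathrm{End}_{\widetilde U}(M)=Z$. For finite-dimensional $G$-modules $E,E'$, the $Z$-module $\Hom_{\widetilde U}(M\otimes E,M\otimes E')$ is free of rank $\dim E\cdot\dim E'$.
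\end{lemma}

\begin{proof}
Give $\frg$ degree $1$, and give the generators of $\mathcal A$ degree $\frac12$. In both cases $\mathrm{gr}\,M=\C[\frh\oplus\C^{2n}]$. We have $M\otimes E=\widetilde U\otimes_{U(\frh)}E$. So the associated graded of the Hom space is the module of covariants from $\frh\oplus\C^{2n}$ to $\Hom(E,E')$.

The $H$-module $\frh\oplus\C^{2n}$ is cofree, and its generic orbits are closed and free. See \cite{Sch78}, and also \cite{CE} for case (B). Its invariants are generated by the symbols of $Z$. In case (FJ) these symbols are the coefficients of the characteristic polynomials of $A$ and $A+v^2$. They generate the same algebra as the basic invariants $\mathrm{tr}A^{2k}$ and $\langle v,A^{2k-1}v\rangle$. The lemma follows by lifting bases.
\end{proof}

We regard $Z$ as a ring of polynomials in $\zeta=(\lambda,\xi)$.

\begin{lemma}\label{lem gram}
Let $E$ be the standard representation of $G_1$ or of $G_2$. Up to a non-zero scalar, the determinant of the composition pairing
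\[ \Hom(M\otimes E,M)\times\Hom(M,M\otimes E)\to Z \]
is $\delta=\prod_{i,j}\prod_{\pm,\pm}(\pm\lambda_i\pm\xi_j+\tfrac12)$. After inverting $\delta$, we have $M\otimes E\cong M^{\dim E}$.
\end{lemma}

\begin{proof}
Let $\delta_0$ be the determinant. After inverting $\delta_0$, the module $M^{\dim E}$ is a summand of $M\otimes E$. By the ranks in Lemma \ref{lem free}, the complement receives no non-zero map from $M\otimes E$. So the complement is zero.

The pairing depends only on $E|_H$, so we may take $E=\C^{2n}$. In case (FJ), consider the covariants $v,Av,\ldots,A^{2n-1}v$. In case (B), replace the last one by $\mathrm{Pf}(A)A^{-1}v$. They are generically independent, and their degrees add up to $2n^2$. Hence their lifts have a non-zero Gram determinant of degree $4n^2$. It is divisible by $\delta_0$. By symmetry, it now suffices to show that $\lambda_1-\xi_1+\frac12$ divides $\delta_0$.

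The first paragraph shows that $\delta_0(\zeta)=0$ if some $\widetilde U$-module $N$ with central character $\zeta$ has $N^\frh=0$ and $\Hom_\frh(E,N)\neq0$. We give such modules for a Zariski dense subset of the hyperplane $\xi_1=\lambda_1+\frac12$.

In case (B), take the finite-dimensional modules with $\xi_1=\lambda_1+\frac12$ for which $(\lambda,\xi-\epsilon_1)$ satisfies Weyl's branching rule.

In case (FJ), write $\mathrm{Ver}(\lambda)$ for the Verma module of highest weight $\lambda-\rho$. Take
\[ N=\Hom_\C\big(\mathrm{Ver}(\xi),\ \mathrm{Ver}(\lambda)\otimes\C[x_1,\ldots,x_n]\big), \]
where the last factor is the oscillator module with weights $(-\frac12-d_i)_i$, $d_i\geq0$. Let $\lambda$ be generic, and put $\xi=\lambda+\epsilon_1+(-\frac12-d_i)_i$ with $d_1=0$. The weight $\xi-\rho$ does not occur in the target, so $N^\frh=0$. After tensoring with $E$, the target is a direct sum of Verma modules, and $\mathrm{Ver}(\xi)$ is one of them.
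\end{proof}

Every irreducible $G$-module occurs in a tensor product of standard representations. Tensoring shifts central characters by weights. So for each $E$ there is an element $\delta_E\in Z$, which is a product of factors $\pm\lambda_i\pm\xi_j+k$ with $k\in\frac12+\Z$, such that $M\otimes E^*$ becomes a summand of a sum of copies of $M$ after inverting $\delta_E$. It follows that
\begin{equation}\label{eq off}
(M\otimes E)^H\otimes_ZN^H\ \xrightarrow{\ \sim\ }\ (N\otimes E)^H
\end{equation}
for every $(\widetilde U,H)$-module $N$ on which $\delta_E$ is invertible. If all $\delta_E$ are invertible on $N$, then $N\cong M\otimes_ZN^H$.

\subsection{Crossing a fence}

Let $R=\C[[t,t']]$, where $t$ belongs to $\mathfrak a$ and $t'$ to $\mathfrak b$. Put $M_\zeta=M\otimes_ZR$, using the character $\zeta+(t,t')$. A {\bf fence} is a linear form $\theta=t_p-t'_j$ with $p\in P$.

Fix a fence $\theta$ and a coset of $\Z^{2n}$ on which $\theta$ takes values in $\frac12+\Z$. Over the discrete valuation ring $R_{(\theta)}$, no coroot takes an integral value. So the translation functors between the characters of this coset are equivalences. We use them to regard all the $M_\zeta$ as objects of one category.

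Each $\Hom(M_\zeta,M_{\zeta'})$ is free by Lemma \ref{lem free}. It has rank one, because $M_\zeta$ and $M_{\zeta'}$ become isomorphic over the fraction field by \eqref{eq off}. Let $g_{\zeta\zeta'}$ be a generator. Put $s(\zeta)=1$ if $\theta(\zeta)>0$, and $s(\zeta)=0$ otherwise.

\begin{lemma}\label{lem fence}
Let $s,s',s''$ be the values of $s$ at $\zeta,\zeta',\zeta''$. Up to a unit, the composite of $g_{\zeta\zeta'}$ and $g_{\zeta'\zeta''}$ is $\theta^kg_{\zeta\zeta''}$, where
\[ 2k=|s-s'|+|s'-s''|-|s-s''|. \]
\end{lemma}

\begin{proof}
Let $d(\zeta,\zeta')$ be the valuation of the composite of $g_{\zeta\zeta'}$ and $g_{\zeta'\zeta}$. It is symmetric, and it vanishes exactly when $M_\zeta\cong M_{\zeta'}$. Let $\beta$ run over the weights of either standard representation. By Lemma \ref{lem gram}, the sum $\sum_\beta d(\zeta,\zeta+\beta)$ is $1$ if $\theta(\zeta)=\pm\frac12$, and is $0$ otherwise.

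Everything is obtained by base change from the generic point of the hyperplane $\theta=\theta(\zeta)$. So $d(\zeta,\zeta+\beta)$ depends only on $\beta$ and $\theta(\zeta)$. If $\beta\neq0$ and $\theta(\beta)=0$, then
\[ d(\zeta,\zeta+\beta)=d(\zeta-\beta,\zeta)=d(\zeta,\zeta-\beta). \]
These two terms of the sum are equal, so both are zero. A step with an endpoint outside $\theta=\pm\frac12$ also has $d=0$. Hence $d=1$ exactly for the steps between $\theta=\frac12$ and $\theta=-\frac12$. The $M_\zeta$ therefore fall into two isomorphism classes according to $s(\zeta)$, and $d=1$ between the classes.
\end{proof}

\section{Coinvariants of projective bimodules}

\subsection{The functor $\Phi$}

Let $\Delta'$ be the principal series of Section \ref{ss soergel}(a) with head $J(\xi,\eta)$. We first deform it.

Let $E'$ be irreducible with extremal weight $\xi-\eta$. Let $\Theta'$ be the corresponding projective $\mathfrak b$-bimodule with right character $\eta+t'$. Let $\Delta_{\xi,\eta}\subset\Theta'$ be the sub-bimodule on which the left centre acts by $\xi+t'$. The module $\mathbb V\Delta_{\xi,\eta}$ is reflexive of rank one over $R_{\mathfrak b}$, hence free. So it is isomorphic to the image under $\mathbb V$ of the deformed Verma module with parameter $\xi+t'$. By the full faithfulness in (b), maps from projectives to $\Delta_{\xi,\eta}$ are the same as maps from the corresponding projectives of $\mathcal O$ to this Verma module. Setting $t'=0$ gives $\Delta_{\xi,\eta}/(t')\cong\Delta'$.

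For a projective $\mathfrak a$-bimodule $\Theta$, define
\[ \Phi(\Theta)=(\Theta\,\Delta_{\xi,\eta}\,M_{\mu,\eta})^H. \]
Its reduction modulo the maximal ideal of $R$ is $C(\Theta/(t)\boxtimes\Delta')$.

The $R$-module $\Phi(\Theta)$ is reflexive. Indeed, $\Delta_{\xi,\eta}$ is the kernel of a map between projective bimodules, and $M$ is flat over $U(\mathfrak b)$. So by Lemma \ref{lem free}, $\Phi(\Theta)$ is the kernel of a map between free modules.

\subsection{The functor $\cC$}

The torus $\mathbf T=T\times(\C^\times)^n$ acts on $\cX\times\mathcal E$. The second factor scales the summands of $\mathcal E$, so that the weights of $\mathcal E$ are fences $t_p-t_j'$. Let $F$ be a direct sum of shifts of the $\IC_y$. Define
\[ \cC(F)=H^*_{\mathbf T,\cK}(\cX\times\mathcal E,F), \]
the equivariant cohomology with supports in $\cK$.

Filter $\cX$ by orbits $i_y\colon O_y\to\cX$. By the Thom isomorphism and parity vanishing, $\cC(F)$ has a filtration with quotients $H^*_{\mathbf T}(O_y,i_y^!F)$, up to shifts. In particular $\cC(F)$ is free over $H_{\mathbf T}^*(\mathrm{pt})$, and it surjects onto its non-equivariant version.

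\begin{theorem}\label{thm functor}
Under the identifications of Section \ref{ss soergel}(b), the functor $\Phi$ is isomorphic to the completion of $\cC$.
\end{theorem}

\begin{proof}
We realize both functors inside $\mathbb V\otimes\mathrm{Frac}(R)$. Both take reflexive values, so it suffices to compare them at primes of height one. For $\nu\in\xi+\Z^n$, put $\Phi_\nu(X)=(XM_{\mu,\nu})^H$. This is an exact functor on finitely generated $\mathfrak a$-bimodules with right character $\mu+t$.

\smallskip
{\it Step 1: $\Phi_\nu\cong\mathbb V\otimes_{R_{\mathfrak a}}R$ if all $\mathrm{Re}(\nu_j)$ are large.}
Let $L$ be simple with $\mathbb VL=0$, and let $I$ be its left annihilator. Let $\Xi_\lambda$ be the analogue of $\Xi$ with right character $\lambda$. The ideal $I$ is not minimal, so it does not annihilate the head of $\Xi_\lambda$. Hence $\Xi_\lambda I=\Xi_\lambda$, and $\Xi_\lambda$ kills $N=LM_{\mu,\nu}$.

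For large $\nu$ we can apply \eqref{eq off} to the module $E$ which defines $\Xi_\lambda$. It shows that $(\Xi_\lambda N)^H$ is a positive number of copies of $N^H$. So $\Phi_\nu(L)=N^H=0$. By Nakayama's lemma, $\Phi_\nu$ kills every object killed by $\mathbb V$. Therefore
\[ \Phi_\nu(X)=\mathbb VX\otimes_S\Phi_\nu(\Xi), \]
and $\Phi_\nu(\Xi)$ is flat over $S$.

The module $\Phi_\nu(\Xi)$ is free over $R$. By the depth formula for flat local maps, its fibre over the closed point of $S$ is free over $R_{\mathfrak b}$. Hence it is free over $S\otimes_{R_{\mathfrak a}}R$. Over the fraction field, each $\lambda'$ contributes one dimension to it. So it has rank one.

\smallskip
{\it Step 2: comparison away from the fences.}
Fix $\nu$ as in Step 1, and put $\Psi(\Theta)=(\Theta\Delta_{\xi,\nu}M_{\mu,\nu})^H$. We construct natural maps
\begin{equation}\label{eq zigzag}
\Phi\longleftarrow\Phi_\xi\longrightarrow\Psi\longleftarrow\Phi_\nu .
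\end{equation}
The modules $(\Delta_{\xi,\eta}M_{\mu,\eta})^H$ and $(\Delta_{\xi,\nu}M_{\mu,\nu})^H$ are reflexive of rank one, hence free. Their generators are homomorphisms from $M_{\mu,\xi}$. These give the first two maps.

In the same way, $(\Delta_{\xi,\nu}M)^H$ is free of rank one over the factorial ring $Z(\mathfrak a)\otimes R_{\mathfrak b}$. A generator gives a natural map $N^H\to(\Delta_{\xi,\nu}N)^H$ for every $N$ on which $Z(\mathfrak b)$ acts by $\nu+t'$. Taking $N=\Theta M_{\mu,\nu}$ gives the third map.

By \eqref{eq off}, all three maps are isomorphisms at every prime of height one which is not generated by a weight of $\mathcal E$.

\smallskip
{\it Step 3: comparison at a weight $\theta=t_p-t_j'$ of $\mathcal E$.}
Over $R_{(\theta)}$, the bimodule $\Theta$ is a direct sum of translation equivalences from $\mu$ to various $\lambda'$. Consider one summand, and put
\[ a=s(\lambda',\xi),\qquad b=s(\mu,\xi),\qquad c=s(\mu,\eta). \]
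We have $s(\lambda',\nu)=s(\mu,\nu)=0$. By Lemma \ref{lem fence}, the three maps in \eqref{eq zigzag} have valuations
\[ \tfrac12(|a-b|+|b-c|-|a-c|),\qquad\tfrac12(|a-b|+b-a),\qquad0 . \]
So on this summand $\Phi=\theta^{bc-ac}\Phi_\nu$. The number $bc$ does not depend on $\lambda'$. Moreover $ac=1$ exactly when $\theta$ is a weight of the fibre $\cK_{\lambda'}$.

Rescale the embedding of $\Phi$ by $\prod_\theta\theta^{1-bc}$. Then, at each weight of $\mathcal E$, the functor $\Phi$ is obtained from $\mathbb V\otimes R$ by multiplying the summand at $\lambda'$ by the Euler class of $\mathcal E/\cK_{\lambda'}$. At the other primes of height one it equals $\mathbb V\otimes R$.

\smallskip
{\it Step 4.}
Forgetting supports gives a map $\cC(F)\to H^*_{\mathbf T}(\cX,F)$. The set $\cK$ contains the zero section. So by the localization theorem, this map is an isomorphism away from the weights of $\mathcal E$. The kernel of such a weight surjects onto $T$, so its fixed points in $\cX$ are the $\lambda'$. Localization at these points gives the description obtained in Step 3.
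\end{proof}

\section{The branching law}

\subsection{Stalks}

Restriction to $\{x\}\times\mathcal E$ and the Thom isomorphism give a natural map $\st\colon\cC(F)\to H^*(F_x)$ to the non-equivariant stalk. It has a second description. Restrict a class to $\cU$, and use the Thom isomorphism to view it as a class on the subbundle $\cU\times\cK_x$ with supports in $\cK$. Forgetting the supports gives an element of $H^*(\cU,F)=H^*(F_x)$, and this element is the stalk. In particular,
\begin{equation}\label{eq dies}
\text{every element of }\st(\cC(F))\text{ vanishes on }\{f\neq0\}\subset\cU\times\mathcal V .
\end{equation}

\begin{proposition}\label{prop head}
\begin{enumerate}
\item $\dim C(\Delta_x\boxtimes\Delta')\leq1$.
\item $C(L_x\boxtimes\Delta')\neq0$ if and only if $\st(\cC(\IC_y))=0$ for all $y>x$.
\end{enumerate}
\end{proposition}

\begin{proof}
For each $y$, choose $s_y\in\cC(\IC_y)$ which restricts to the Thom class over $O_y$. By parity vanishing, the map $\mathrm{Ext}_T^*(\IC_y,F)\to H_T^*(O_y,i_y^!F)$ is onto. The filtration by orbits then shows that $\cC(\IC_x)$ is spanned over $H^*_{\mathbf T}(\mathrm{pt})$ by the images of the $s_y$, $y\leq x$, under morphisms to $\IC_x$.

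Let $\mathrm{rad}\subset\cC(\IC_x)$ be spanned by the images of $\cC(\IC_y)$ for $y\neq x$, the images of endomorphisms of positive degree, and the multiples of $t,t'$. By Theorem \ref{thm functor} and right exactness,
\[ C(L_x\boxtimes\Delta')=\cC(\IC_x)/\mathrm{rad}. \]
By (a), the surjection $\Theta_x\to\Delta_x$ kills all maps from $\Theta_y$ with $y<x$, and all non-invertible endomorphisms. So $C(\Delta_x\boxtimes\Delta')$ is spanned by the image of $s_x$. This proves (1).

Suppose that all the stalks in (2) vanish. Then $\st$ kills $\mathrm{rad}$, while $\st(s_x)\neq0$. So the quotient is non-zero.

Conversely, let $s\in\cC(\IC_y)$ have a non-zero stalk, with $y>x$. By parity vanishing, every linear form on the stalk of $\IC_y$ at $x$ is induced by an element of $\mathrm{Ext}^*_T(\IC_y,\IC_x)$. So some element of $\mathrm{rad}$ has a non-zero stalk. Expand it as in the first paragraph. Apart from a scalar multiple of $s_x$, every term lies in $\mathrm{rad}$ and has zero stalk. So the scalar is non-zero, and $s_x\in\mathrm{rad}$.
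\end{proof}

\begin{proposition}\label{prop generic}
$Q$ supports $P$ if and only if $\st(\cC(\IC_y))=0$ for all $y>x$.
\end{proposition}

\begin{proof}
One direction follows from \eqref{eq dies}. For the other, suppose that the map in Definition \ref{def support} has a kernel for generic $v$. Over an open subset of $\mathcal V$, these kernels form a local subsystem of a constant system. So there is one class $s\neq0$ which lies in the kernel for all generic $v$. We show that $s\in\st(\cC(\IC_y))$.

Let $Y\to\overline{O_y}$ be an equivariant projective resolution, and let $Y^\circ$ be the preimage of $\cU$. By the decomposition theorem, we may view $s$ in $H^*(Y^\circ)$. By parity vanishing, it extends to $Y$. Let $D$ be a resolution of the closure of $\{f=0\}\subset Y^\circ\times\mathcal V$ in $Y\times\mathcal V$.

We use three theorems of Deligne \cite{De}. First, a class on a smooth projective variety which vanishes outside a closed subset is a Gysin image from a resolution of that subset. So $s$ is in the image of $H^*(D_v)\to H^*(Y^\circ)$ for generic $v$. Second, the monodromy on $H^*(D_v)$ is semisimple, so $s$ is the image of an invariant class. Third, invariant classes extend to $D$. Hence $s$ is a Gysin image from $D$. It therefore vanishes on the whole set $\{f\neq0\}\subset Y^\circ\times\mathcal V$.

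The function $f$ is linear in the $a_{-q^j}$. So $\{f=1\}$ is an affine bundle over the complement of $\cK$ in $Y^\circ\times\cK_x$, and $s$ vanishes on this complement. Thus $s$ comes from a Borel--Moore class on $\cK\times_\cX Y^\circ$. Since $s$ extends to $Y$, strictness of weights allows us to choose this class of lowest weight. Classes of lowest weight extend from an open subset, so this one extends to $\cK\times_\cX Y$. Projecting to the summand $\IC_y$ gives an element of $\cC(\IC_y)$ with stalk $s$.
\end{proof}

\subsection{Main results}

\begin{theorem}\label{thm law}
In either case (FJ) or (B), let $\pi,\sigma$ be irreducible with diagrams $P,Q$. Then $\Hom_H(\pi\widehat\otimes\sigma\widehat\otimes\omega,\C)\neq0$ if and only if $P$ and $Q$ support each other.
\end{theorem}

\begin{proof}
Let $\Delta\to L$ and $\Delta'\to L'$ be the surjections from the principal series onto the Harish-Chandra modules of $\pi$ and $\sigma$. By Proposition \ref{prop head}(1) and Lemma \ref{lem exist}, the space $\Delta\otimes\Delta'\otimes\mathcal A$ has a unique invariant functional $\ell$ up to a scalar, and $\ell$ is continuous. So the Hom space is non-zero exactly when $\ell$ factors through $L\otimes L'\otimes\mathcal A$.

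The kernel of $\Delta\otimes\Delta'\to L\otimes L'$ is the sum of the kernels of the maps to $L\otimes\Delta'$ and to $\Delta\otimes L'$. By the uniqueness of $\ell$, the condition is therefore that $C(L\boxtimes\Delta')$ and $C(\Delta\boxtimes L')$ are both non-zero. Now apply Propositions \ref{prop head}(2) and \ref{prop generic} with each factor in the role of $\mathfrak a$.
\end{proof}

The group $\widehat G$ is a product over the pairs of classes $\pm c$, and $\cK$ is a product accordingly. By Proposition \ref{prop generic} and the K\"unneth formula, support can be tested on each pair of classes separately. The points of $P$ of class $\pm c$ interact only with the points of $Q$ of class $\pm c+\frac12$.

To {\bf erase} a pair $\pm p$ means to replace it by $\pm(z,z)$ for a new generic $z\in\C$. Such a pair imposes no condition. Let $(P',Q')$ be obtained by erasing the points of class $\frac12$ in $P$ and those of class $0$ in $Q$. Let $(P'',Q'')$ be obtained by erasing all the other points instead.

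\begin{theorem}\label{thm transfer}
For all $P$ and $Q$,
\[ m_{\Sp}(P,Q)=m_{\SO}(P',Q')\cdot m_{\SO}(Q'',P''). \]
\end{theorem}

\begin{proof}
By the preceding remarks, $m_{\Sp}(P,Q)=m_{\Sp}(P',Q')\,m_{\Sp}(Q'',P'')$. In each of these two pairs, the first diagram has no point of class $\frac12$ and the second has no point of class $0$. So the classes which occur have the same types in cases (FJ) and (B). The data of Section \ref{ss geometry} are then identical in the two cases, and Theorem \ref{thm law} applies.
\end{proof}

\section{Isolated critical points}

The next criterion involves no cohomology.

\begin{theorem}\label{thm isolated}
Suppose that, for some $v_0\in\mathcal V$, the origin is an isolated point of
\[ \{A\in\mathcal N:\ \partial_vf(A,v_0)=0\}. \]
Then $Q$ supports $P$.
\end{theorem}

\begin{proof}
Let $y>x$. Let $\mathbb B\subset\mathcal N$ be a small closed ball with boundary $\mathbb S$. The complex $F=\IC_y|_{\mathbb B}[-\dim O_x]$ is perverse. Its stalk $H^*(F_0)=H^*(\mathbb B,F)$ lies in negative degrees. Let $s\in\st(\cC(\IC_y))$.

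The gradient $\partial_vf(A,v_0)$ does not vanish on $\mathbb S$. Put $v(A)=v_0+\epsilon\,\overline{\partial_vf(A,v_0)}$. For small $\epsilon>0$, we have $\mathrm{Re}f(A,v(A))>\mathrm{Re}f(A,v_0)$ on $\mathbb S$. So by \eqref{eq dies}, the class $s$ vanishes on
\[ \mathbb S^+=\{A\in\mathbb S:\ \mathrm{Re}f(A,v_0)\geq0\}. \]
It remains to show that $H^k(\mathbb B,\mathbb S^+;F)=0$ for $k<0$. There is an exact sequence
\[ H_c^k(\mathbb B\setminus\mathbb S,F)\to H^k(\mathbb B,\mathbb S^+;F)\to H_c^k(\mathbb S\setminus\mathbb S^+,F). \]
A perverse sheaf on a Stein space has no compactly supported cohomology in negative degrees. So the first term vanishes.

If $f_{v_0}$ is zero on $\mathcal N$, then $\mathbb S^+=\mathbb S$ and we are done. Otherwise we use the stratified Milnor fibration theorem \cite{CSS}. It says that $f_{v_0}/|f_{v_0}|$ is a locally trivial fibration on $\mathbb S\setminus\{f_{v_0}=0\}$, whose fibre is the open Milnor fibre $\mathcal M$. So $\mathbb S\setminus\mathbb S^+$ is the product of $\mathcal M$ and an open interval. The third term is then $H_c^k(\mathcal M,F[-1])$. It vanishes, because $\mathcal M$ is Stein and $F[-1]|_{\mathcal M}$ is perverse.

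Hence $s=0$, and Proposition \ref{prop generic} applies.
\end{proof}

\section{Interlacing}

We fix the classes $\pm c$ in $P$ and $\pm c+\frac12$ in $Q$, and discard the other points. Let $W$ be the space attached to $Q$, with basis $\{w_q\}$. Put $\varepsilon=1$ if the form on $V$ is alternating, and $\varepsilon=-1$ otherwise. The form on $W$ is of the opposite kind. For $c\in\frac12\Z$ this follows from the table of types, and for other $c$ we choose it so.

We grade $V$ by classes, and $W$ by classes shifted by $\frac12$. All bases below are homogeneous, and all bilinear forms have total class zero. We write $u\cdot u'=u\otimes u'+\varepsilon u'\otimes u$.

\subsection{The moment map}

Through the forms $\langle A\,\cdot,\cdot\rangle$, the dual of $\mathcal N$ is identified with
\[ \mathcal N^*=\mathrm{span}\{e_p\cdot e_{p'}:\ p+p'>0\}. \]
Up to a scalar, the differential of $f_v$ at $0$ is $\mathbf m(v)=\sum_ja_{q^j}\cdot a_{-q^j}$.

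Let $v$ be generic, and define $\psi\colon W\to V$ by $\psi(w_q)=a_q$. We call an $\varepsilon$-symmetric form $B$ on $V$ {\bf critical} if $B(e_p,a_q)=0$ whenever $p+q>0$. We call it {\bf trivial} if it vanishes on $\mathcal N^*$. We say that $P$ is {\bf dominated} if every critical form is trivial, that is, if $d\mathbf m$ is onto at $v$. In that case the linear parts of the equations in Theorem \ref{thm isolated} already force $A=0$. So if $P$ is dominated, then $Q$ supports $P$.

For subsets $X,X'\subset P$ of opposite classes, put
\[ T(X,X')=\{q\in Q:\ -p'<q<p\text{ for some }p\in X,\ p'\in X'\}. \]

\begin{lemma}\label{lem minor}
The $X\times X'$ minor of a generic element of $\mathcal N^*$ is non-zero if and only if $X=\{p^i\}$ and $X'=\{-r^i\}$ for some matching. The matching is deficient exactly when $|T(X,X')|<|X|$.
\end{lemma}

\begin{proof}
The terms of the minor are indexed by the bijections $p\mapsto p'$ from $X$ to $X'$ with $p+p'>0$. Each bijection is a union of paths and cycles. If $\varepsilon=-1$, the terms which contain an odd cycle cancel under reversal of that cycle.

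Conversely, take a matching and replace its even cycles by $2$-cycles. The resulting monomial determines the bijection, up to reversal of odd cycles. Odd cycles occur only for $\varepsilon=1$, and then reversal preserves the sign. So the monomial survives. The last assertion is the definition of deficiency.
\end{proof}

We call $u\cdot u'$ {\bf split} if $u(e_p)u'(a_q)=0$ and $u'(e_p)u(a_q)=0$ whenever $p+q>0$. A split form is critical.

\begin{lemma}\label{lem split}
If $P$ has no deficient matching, then every split form is trivial.
\end{lemma}

\begin{proof}
Suppose that $u\cdot u'$ is split and non-trivial, with the supports $X,X'$ as small as possible. Put $T=T(X,X')$. The vector $u$ lies in the left kernel of the $X\times T$ submatrix of $\psi$. Every vector in this kernel forms a split form with $u'$. The kernel is spanned by its vectors of minimal support. So by minimality, it is the line through $u$.

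The non-zero entries of this submatrix are generic, and no column is zero. By Hall's marriage theorem, some subset of $X$ has fewer neighbours in $T$ than elements. That subset supports a kernel vector, so it is $X$. Hence $|T|=|X|-1$, and the submatrix has full column rank. The same argument applies to $X'$ and $-T$.

The $X\times X'$ block of $\mathbf m(v)$ is $\sum_{q\in T}\pm a_q\otimes a_{-q}$. So it has corank one, and its kernels are spanned by $u$ and $u'$. Choose $e\in\mathcal N^*$ with $(u\cdot u')(e)\neq0$. The $X\times X'$ minor of $\mathbf m(v)+se$ then has a non-zero derivative at $s=0$. By Lemma \ref{lem minor}, there is a deficient matching.
\end{proof}

\begin{lemma}\label{lem koszul}
If $Q$ is dominated, then every critical form on $V$ is a sum of split forms.
\end{lemma}

\begin{proof}
Let $B$ be critical, and put $h(e,w)=B(e,\psi w)$. Write $h=h^1+h^2$, where $h^i$ is supported on the pairs $(p,q)$ with $p_i+q_i<0$. Put $k^i(w',w)=h^i(\psi w',w)$. This form is supported on the pairs with $q'_i+q_i<0$.

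The sum $k^1+k^2$ is $\varepsilon$-symmetric. So
\[ \beta=k^1-\varepsilon(k^1)^t=-k^2+\varepsilon(k^2)^t \]
is $(-\varepsilon)$-symmetric and is supported on the pairs with $q+q'<0$. Identify $w_q^*$ with $w_{-q}$, and $e_p^*$ with $e_{-p}$. Then $\beta$ lies in the space $\mathcal N^*$ of the diagram $Q$, and $\psi^t$ is a generic point for that diagram. Since $Q$ is dominated, there is a form $\gamma$ on $V\times W$, supported on $p+q<0$, with
\[ \beta(w',w)=\gamma(\psi w',w)-\varepsilon\gamma(\psi w,w'). \]
Replace $h^1,h^2$ by $h^1-\gamma,h^2+\gamma$. Then both $k^i$ are $\varepsilon$-symmetric.

Next we arrange that the $h^i$ vanish on $V\times\ker\psi$. Let $Y\subset V^*$ be the annihilator of $\mathrm{im}\,\psi$. For $z\in\ker\psi$, put $u_z=h^1(\cdot,z)=-h^2(\cdot,z)$. The symmetry of $k^1$ gives $u_z\in Y$. Choose a basis $\{y\}$ of $Y$ which is adapted to both coordinate filtrations. Let $d_i(y)$ be the largest $i$-th coordinate in the support of $y$. Write $u_z=\sum_y\tau_y(z)y$.

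For $i=1,2$, let $W^i$ be spanned by the $w_q$ with $q_i>-d_i(y)$. The support condition on $h^i$ shows that $\tau_y$ vanishes on $\ker\psi\cap W^i$. Extend $\tau_y$ to a linear form $\tau^1$ on $W$ which vanishes on $W^1$. Extend $-\tau_y$ to a form $\tau^2$ which vanishes on $W^2$. Then $\tau^1+\tau^2$ vanishes on $\ker\psi$, so it equals $u\circ\psi$ for some $u\in V^*$. The form $y\cdot u$ is split. For each $y$, subtract this form from $B$ and subtract $y\otimes\tau^i$ from $h^i$. The $k^i$ do not change, and the $h^i$ now vanish on $V\times\ker\psi$.

It follows that $h^i(e,w)=B^i(e,\psi w)$ for some $\varepsilon$-symmetric forms $B^i$. The difference $B-B^1-B^2$ lies in $Y\cdot Y$, so it is a sum of split forms.

Finally, $B^i(e_p,a_q)=0$ whenever $p_i+q_i>0$. This condition involves only one filtration on $V$ and one on $W$. By Gaussian elimination, there are bases adapted to these filtrations in which $\psi$ is a partial permutation matrix. In such bases, the condition says that certain matrix entries of $B^i$ vanish. So each monomial of $B^i$ is split.
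\end{proof}

\begin{theorem}\label{thm sufficient}
If $P$ and $Q$ interlace, then both are dominated. In particular $m(\pi,\sigma)=1$.
\end{theorem}

\begin{proof}
We use induction on $|P|+|Q|$, allowing the two sizes to differ. Take a point with the largest first coordinate, say $p\in P$. Neither $p$ nor $-p$ lies between two points of $Q$. So $P\setminus\{\pm p\}$ and $Q$ still interlace. By induction, $Q$ is dominated for this smaller pair, and hence also for the original pair. Lemmas \ref{lem koszul} and \ref{lem split} now show that $P$ is dominated. The last assertion follows from Theorems \ref{thm isolated} and \ref{thm law}.
\end{proof}

\subsection{Obstructions}

Let $X,X'$ come from a deficient matching, as in Lemma \ref{lem minor}. We say that $q\in Q$ {\bf shields} the matching if the following two conditions hold, possibly after exchanging $X$ and $X'$:
\begin{itemize}
\item each of $q$ and $-q$ lies below some point of $X$ and below no point of $X'$;
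\item $X'$ contains a pair $\pm p$ with $D_q(p)=-\varepsilon D_q(-p)$.
\end{itemize}
Here $D_q(p)$ is the eigenvalue of $D_q$ on $e_p$. Under the first condition, it is $\pm1$ for $p\in X'\cap-X'$.

\begin{proposition}\label{prop obstruction}
If $P$ has a deficient matching which no point shields, then $Q$ does not support $P$.
\end{proposition}

\begin{proof}
Put $m=|X|$ and $T=T(X,X')$. For linear forms $u,u'$ supported on $X,X'$, let $\check u,\check u'\in V$ be the dual vectors. They are supported on $-X$ and $-X'$. Define $A\in\mathrm{Lie}\,\widehat G$ by
\[ Az=u(z)\check u'+\varepsilon u'(z)\check u . \]
These operators are parametrized by the total space of $\mathcal O(-1,-1)$ over $\mathbb P^{m-1}\times\mathbb P^{m-1}$. Let $Y_1$ be a sufficiently small Zariski neighbourhood of the zero section. The Cayley transform maps $Y_1$ to $\cX$.

Let $z=a+D_qAz$ with $a\in V_{>q}$, as in \eqref{eq chart}. Impose $u(z)=0$ if $q\in T$, and impose $u'(z)=0$ if $-q\in T$.

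\smallskip
{\it Claim:} $Az$ has no component in $V_{<q}$.

\smallskip
By symmetry, it suffices to treat the term $u'(z)\check u$. We may assume that $-q$ lies below a point of $X$, and that $-q\notin T$. Then $q$ lies below no point of $X'$. So $u'(a)=0$, and
\[ u'(z)\big(1-\varepsilon u'(D_q\check u)\big)=u(z)\,u'(D_q\check u'). \]
The bracket is invertible on $Y_1$. There are three cases.
\begin{itemize}
\item If $q\in T$, then $u(z)=0$.
\item If $q$ lies below no point of $X$, then $Aa=0$. So $z=a$ and $u(z)=0$.
\item Otherwise the first shielding condition holds. The contribution of a pair $\pm p\subset X'$ to $u'(D_q\check u')$ is a multiple of $D_q(p)-\varepsilon D_q(-p)$. This is zero, because $q$ does not shield.
\end{itemize}
In each case $u'(z)=0$, which proves the claim.

As $q$ runs over $q^1,\ldots,q^n$, we have imposed $|T|$ equations on the subbundle $Y_1\times\cK_x$ of $Y_1\times\mathcal E$. They form a section of a sum of line bundles $\mathcal O(1,0)$ and $\mathcal O(0,1)$. By the claim, the localized Euler class of this section is an algebraic cycle supported in $\cK$.

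Translate this cycle by $\widehat P$ to get a cycle over $\widehat P\times Y_1$. Take its closure over a smooth projective $\widehat P$-equivariant compactification $Y$ of $\widehat P\times Y_1$ which maps to $\cX$. The direct image $F$ of $\C_Y$ is a sum of shifts of the $\IC_y$. We obtain a class in $\cC(F)$, with stalk $s$.

We compute $s$ on the part of $Y_1$ near the zero section. The subbundle used there and the subbundle over $\cU$ are both graphs over $\cK_x$ which contain $\cK$. They are joined by a linear homotopy through such graphs. So on this part $s$ is the Euler class, a product of $|T|$ hyperplane classes.

Choose $e\in\mathcal N^*$ whose $X\times X'$ block is invertible. Let $u$ run over a small sphere, and let $u'$ be the complex conjugate of the vector $e(u,\cdot)\in\C^{X'}$. This gives a map $\mathbb P^{m-1}\to Y_1$ on which $e(A)\neq0$. Its image in $\cX$ is close to $x$ and misses $\overline{O_x}$. The two hyperplane classes pull back to opposite generators of $H^2(\mathbb P^{m-1})$. Since $|T|<m$, the pullback of $s$ is non-zero.

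The summands $\IC_x$ of $F$ vanish outside $\overline{O_x}$. So $s$ has a non-zero component in some $\IC_y$ with $y>x$. Proposition \ref{prop generic} finishes the proof.
\end{proof}

\begin{theorem}\label{thm necessary}
Suppose that all points $(a,b)$ of class $0$ in $P$ and $Q$ satisfy $ab\geq0$. Then $m(\pi,\sigma)=1$ if and only if $P$ and $Q$ interlace.
\end{theorem}

\begin{proof}
By Theorems \ref{thm law} and \ref{thm sufficient} and Proposition \ref{prop obstruction}, it suffices to exclude shielding. A pair $\pm p\subset X'$ must have class $0$ or $\frac12$.

In class $0$, shielding puts $p$ and $-p$ in opposite quadrants $NW$ and $SE$ of $q$. This forces $p_1p_2<0$. In class $\frac12$, it puts both points in $NW$ or both in $SE$. This forces $q_1q_2<0$, and $q$ has class $0$. Both conclusions contradict the hypothesis.
\end{proof}

\subsection{Examples}

\begin{example}
Let $n=1$ and let $\pi$ be trivial, so that $P=\{\pm(1,1)\}$. The only matching in $P$ is $-(1,1)<(1,1)$. It cannot be shielded, and it requires a point of $Q$ in between. So $Q$ must be $\{\pm(\frac12,\frac12)\}$ or $\{\pm(\frac12,-\frac12)\}$. Both diagrams interlace with $P$. They are the diagrams of the even and the odd Weil representation, as expected.
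\end{example}

\begin{example}\label{ex shield}
Let $n=3$, and let $z$ be generic. Take
\[ P=\{\pm r,\ \pm r',\ \pm c\},\qquad Q=\{\pm q,\ \pm w,\ \pm(z,z)\}, \]
where $r=r'=(\frac32,\frac32)$, $c=(\frac12,-\frac12)$, $q=(1,1)$ and $w=(1,-1)$. The matching $c<r$, $-c<r'$ has only the point $q$ in between. So it is deficient, and $P$ and $Q$ do not interlace. The matching is shielded by $w$. We show that $m(\pi,\sigma)=1$.

For $Q$, the space $\mathcal N^*$ is spanned by $w_q\cdot w_q$, and $-q<c<q$. So $Q$ is dominated.

For $P$, put $\Pi=\mathrm{span}\{e_r,e_{r'}\}$. An element of $\mathcal N$ is a triple $\alpha,\beta\in\Pi^*$, $\gamma\in\wedge^2\Pi^*$. Up to a sign in the last term, \eqref{eq f} reads
\[ f=b_1\alpha(a)+b_2\beta(a)+\gamma(a,b)+\gamma(a',b')+\big(\alpha(a')\beta(b')+\beta(a')\alpha(b')\big), \]
with $a,b,a',b'\in\Pi$ and $b_1,b_2\in\C$. We solve $\partial_vf=0$ at a generic point.

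The derivatives in $b_1$ and $b_2$ give $\alpha=s_1l$ and $\beta=s_2l$, where $l$ spans the annihilator of $a$. The derivative in $b$ gives $\gamma=0$. The derivative in $a$ gives $b_1s_1+b_2s_2=0$. The derivative in $b'$ gives $s_1s_2=0$. So the origin is the only solution, although it is not reduced. Theorems \ref{thm isolated} and \ref{thm law} give $m(\pi,\sigma)=1$.
\end{example}

\end{document}
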